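\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\vv{\mathsf v}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Asymptotic velocity and moments for NLS]
{On the asymptotic velocity and the high order moments of bounded solutions to nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every solution to an energy subcritical NLS which remains bounded in $H^1$ has an asymptotic distribution of velocities, and we compute the limit of its high order moments. No condition is imposed on the dimension, on the sign of the nonlinearity, or on the size, symmetry or time decay of the solution. In the mass supercritical case the solution splits into a free wave and finitely many clusters, each with a limiting mass and a limiting velocity.
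\end{abstract}

\maketitle

\section{Introduction}

We start from the free waves $e^{it\Delta}f$ on $\R^d$, and we denote by $\vv=-2i\nabla$ the velocity operator. It is classical (see \cite{D}) that, for every $f\in L^2$ and every bounded continuous function $\psi$,
\begin{equation}\label{dollard}
\lim_{t\to\infty}\big\|\big(\psi(x/t)-\psi(\vv)\big)e^{it\Delta}f\big\|_{L^2}=0 .
\end{equation}
Hence the mass of a free wave, as a measure in the variable $x/t$, has a limit. If $f\in\Sigma_s=\{f\in H^s: |x|^sf\in L^2\}$, the moments converge too:
\begin{equation}\label{freemom}
\lim_{t\to\infty}\int_{\R^d}\Big|\frac xt\Big|^{2s}|e^{it\Delta}f|^2dx=2^{2s}\|f\|_{\dot H^s}^2 .
\end{equation}

Tzvetkov and Visciglia \cite{TV} extended \eqref{freemom} to the defocusing NLS on the line with a potential, with $f$ replaced by the scattering state on the right hand side. They assume that the linear operator is nonnegative and asymptotically complete, and that the solution decays like $t^{-1/2}$. These hypotheses rule out bound states and solitons. Without them, the soliton resolution conjecture predicts that the mass in the variable $x/t$ still converges, to the law of a free wave plus one Dirac mass for each soliton velocity.
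\medskip

The purpose of this paper is to prove this prediction for every solution which is bounded in the energy space. We consider, in any dimension $d\geq1$,
\begin{equation}\label{NLS}
\begin{cases}
(i\partial_t+\Delta+V(x))u+F(u)=0,\quad (t,x)\in[0,\infty)\times\R^d,\\
u(0,x)=f\in H^1(\R^d).
\end{cases}
\end{equation}
Here $F(z)=N(|z|^2)z$, with $N$ real valued, is of class $C^1$ in the real sense, and
\begin{equation}\label{hypF}
|F'(z)|\lesssim |z|^{p_1}+|z|^{p_2},\qquad 0<p_1\leq p_2<2^*-2,
\end{equation}
where $2^*=2d/(d-2)$ if $d\geq3$ and $2^*=\infty$ if $d=1,2$. The potential $V\in C^1\cap L^\infty$ is real valued and, for some $\epsilon_0\in(0,1]$,
\begin{equation}\label{hypV}
|\nabla V(x)|\lesssim\langle x\rangle^{-1-\epsilon_0}.
\end{equation}
Thus $V$ may be large, trapping or long range, and it may have bound states. On the solution $u\in\mathcal C([0,\infty);H^1)$ we only require
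\begin{equation}\label{bounded}
E:=\sup_{t\geq0}\|u(t)\|_{H^1}<\infty .
\end{equation}
By the conservation laws, \eqref{bounded} holds for all data if $p_2<4/d$, or if $N$ is bounded from above. This covers the focusing mass subcritical equations, the defocusing ones, and those with a focusing power dominated by a higher defocusing power. In these cases the statements below hold for every $f\in H^1$ as far as \eqref{bounded} is concerned.

We define the measures $\mu_t$, of total mass $M=\|f\|_{L^2}^2$, by
$$\int\psi\,d\mu_t=\int_{\R^d}\psi(x/t)|u(t,x)|^2dx .$$
Our first result is the existence of the asymptotic velocity.

\begin{theorem}\label{velocity}
Assume \eqref{hypF}, \eqref{hypV} and \eqref{bounded}. Then there is a positive measure $\mu$ on $\R^d$, of total mass $M$, such that
$$\lim_{t\to\infty}\int_{\R^d}\psi(x/t)|u(t,x)|^2dx=\int\psi\,d\mu$$
for every bounded continuous function $\psi$.
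\end{theorem}

Next we turn to the moments. No uniform bound on high Sobolev norms is needed.

\begin{theorem}\label{moments}
Assume \eqref{hypF}, \eqref{hypV} and \eqref{bounded}. Let $s\geq1$ be real, and suppose that $\int|x|^{2s}|u(t,x)|^2dx$ is bounded on bounded time intervals. Then
\begin{equation}\label{momlim}
\lim_{t\to\infty}\int_{\R^d}\Big|\frac xt\Big|^{2s}|u(t,x)|^2dx=\int|v|^{2s}d\mu(v)\in[0,\infty].
\end{equation}
\end{theorem}

For $s=1$ the hypothesis just means $f\in\Sigma_1$, and the limit is finite. For integer $s$ it holds as soon as $f\in\Sigma_s$ and the $H^s$ regularity is propagated.
\medskip

Finally, we identify $\mu$ when the dispersed part of the solution interacts at short range.

\begin{theorem}\label{resolution}
Assume \eqref{hypF}, \eqref{hypV}, \eqref{bounded}, and moreover
\begin{equation}\label{short}
p_1>4/d,\qquad |V(x)|\lesssim\langle x\rangle^{-1-\epsilon_0}.
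\end{equation}
Then there exist $f_+\in H^1$, finitely many distinct velocities $v_0=0,v_1,\dots,v_J$, masses $m_0,\dots,m_J\geq0$, and functions $u_j(t)$ bounded in $H^1$, such that for every $\sigma<1$
\begin{equation}\label{decomp}
\lim_{t\to\infty}\Big\|u(t)-e^{it\Delta}f_+-\sum_{j=0}^Ju_j(t)\Big\|_{H^\sigma}=0,
\end{equation}
$$\supp u_j(t)\subset\{|x-v_jt|\leq o(t)\},\qquad \lim_{t\to\infty}\|u_j(t)\|_{L^2}^2=m_j .$$
For $j\geq1$ we have $m_j\geq\epsilon_*$, where $\epsilon_*>0$ depends only on $d,F,E$. Moreover
\begin{equation}\label{mu}
\mu=2^{-d}|\hat f_+(v/2)|^2dv+\sum_{j=0}^Jm_j\delta_{v_j}.
\end{equation}
In particular, under the hypothesis of Theorem \ref{moments},
\begin{equation}\label{final}
\lim_{t\to\infty}\int_{\R^d}\Big|\frac xt\Big|^{2s}|u(t,x)|^2dx=2^{2s}\|f_+\|_{\dot H^s}^2+\sum_{j=1}^Jm_j|v_j|^{2s}.
\end{equation}
\end{theorem}

The same statements hold as $t\to-\infty$, by time reversal. We add some comments.

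\begin{remark}
Theorem \ref{resolution} is soliton resolution at the scale $|x|\sim t$. We do not prove that a cluster $u_j$ is a sum of solitons, and we do not reach $\sigma=1$ in \eqref{decomp}. The multi-solitons of \cite{CMM} show that any number of nonzero velocities can occur.
\end{remark}

\begin{remark}
Large bounded solutions were studied by Tao, for the radial cubic equation in $\R^3$ in \cite{T1} and for mass supercritical equations with $d\geq5$ in \cite{T2}. In \cite{T2} the solution is split into a free wave and a bounded number of pieces which are compact up to translations. This is finer than \eqref{decomp} at the unit scale, but it does not describe the motion of the pieces. Decompositions into a free wave and a weakly localized part, for radial solutions or for spatially localized interactions, are developed in \cite{LS}, \cite{SW}; see also \cite{SS} for defocusing equations with a potential.

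The closest work to Theorem \ref{resolution} is the recent preprint of Jia \cite{J} on the focusing $\dot H^{1/2}$-critical power. There too the solution is localized by cut-offs in $x/t$, and the number of velocities at which it concentrates is bounded. For that power the two results overlap, and the picture of a finite exceptional set of velocities should be credited to \cite{J}. We do not know of an earlier version of Theorems \ref{velocity} and \ref{moments} for general nonlinearities, nor of Theorem \ref{resolution} in the whole range \eqref{short}.
\end{remark}

\begin{remark}
For the linear $N$-body problem the asymptotic velocity goes back to Graf \cite{G} and Derezi\'nski \cite{De} (see also \cite{DG}). It rests on a convex weight which is flat in the directions where particles are bound. We borrow this principle. However, for NLS the bound regions depend on the solution, and they may split, merge, or be arbitrarily many.

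Our main observation is that the weight can be selected by a maximization. The function $\Gamma(t,b)=\int(x\cdot e-b)_+|u|^2dx$ satisfies a virial identity on the hyperplane $x\cdot e=b$, in the spirit of \cite{PV}, which has the wrong sign when the hyperplane cuts a soliton. We replace $\Gamma$ by its sup-convolution in $b$, a device from the theory of viscosity solutions \cite{CIL}. At a maximum point $\partial_b^2\Gamma$, which is the mass density on the hyperplane, is small. So the hyperplane avoids the solitons, and we obtain convexity in time up to a power saving error, whatever the sign of the nonlinearity.
\end{remark}

\section{Virial identities and almost convexity}

From now on the implicit constants may depend on $d,F,V,E$ and $s$. We set
$$\Pi=\operatorname{Im}(\bar u\nabla u),\qquad P=|u|^2N(|u|^2)-\int_0^{|u|^2}N,\qquad D=\frac xt-\vv .$$
Then $|P|\lesssim\sum_{i=1,2}|u|^{p_i+2}$. Since $Du=2ie^{i|x|^2/4t}\nabla(e^{-i|x|^2/4t}u)$, we also have $|Du|\geq2|\nabla|u||$.

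For a smooth real weight $A(t,x)$, let $\mathcal I_A=\int(\partial_tA|u|^2+2\nabla A\cdot\Pi)dx$. It is the time derivative of $\int A|u|^2dx$ whenever the latter is finite. We shall use the classical virial identity
\begin{multline}\label{virial}
\frac{d}{dt}\mathcal I_A=\int\Big(\partial_t^2A|u|^2+4\nabla\partial_tA\cdot\Pi+4\nabla^2A(\nabla u,\nabla\bar u)\\
-\Delta^2A|u|^2-2\Delta A\,P+2\nabla A\cdot\nabla V|u|^2\Big)dx .
\end{multline}
It holds if the derivatives of $A$ are bounded, and also for weights of quadratic growth if $f\in\Sigma_1$ (see \cite[Section 6.5]{Ca}). For $A=tg(x/t)$ it reads
\begin{equation}\label{conic}
\frac{d}{dt}\mathcal I_A=\int\Big(\frac1t\nabla^2g(Du,\overline{Du})-\frac1{t^3}\Delta^2g|u|^2-\frac2t\Delta g\,P+2\nabla g\cdot\nabla V|u|^2\Big)dx,
\end{equation}
where $g$ and its derivatives are evaluated at $x/t$. The conservation of mass, localized by a cut-off at scale $Kt$, gives
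\begin{equation}\label{tight}
\int_{|x|>2Kt}|u(t)|^2dx\leq\int_{|x|>Kt}|f|^2dx+\frac CK .
\end{equation}
Hence the family $(\mu_t)_{t\geq1}$ is tight. Similarly $\|xu(t)\|_{L^2}\lesssim\|xf\|_{L^2}+t$.

We shall need an elementary lemma.

\begin{lemma}\label{almost}
Let $\delta\in(0,1)$, and let $\Phi:[T_0,\infty)\to\R$ satisfy $\Phi(t)=O(t)$. Assume that for every $T\geq T_0$ there is a convex function $\Psi_T$ on $[T,4T]$ with $|\Phi-\Psi_T|\leq KT^{1-\delta}$ on this interval. Then $L=\lim_{t\to\infty}\Phi(t)/t$ exists, and
\begin{equation}\label{almostbound}
\Phi(t)\leq\Phi(T_0)+L(t-T_0)+C_\delta KT_0^{-\delta}t,\qquad\forall t\geq T_0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $T_n=2^nT_0$, and let $\sigma_n$ be the slope of the chord of $\Phi$ over $[T_n,T_{n+1}]$. The $\sigma_n$ are bounded, and the convexity of $\Psi_{T_n}$ gives $\sigma_{n+1}\geq\sigma_n-CKT_n^{-\delta}$. Hence $\sigma_n$ has a limit $L$, and $\sigma_n\leq L+C_\delta KT_n^{-\delta}$. On $[T_n,T_{n+1}]$, up to an error $CKT_n^{1-\delta}$, the function $\Phi$ lies below its chord and, for $n\geq1$, above the continuation of the previous chord. Both assertions follow.
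\end{proof}

Next we fix a unit vector $e$, we write $x_e=x\cdot e$, and we define
$$\Gamma(t,b)=\int\big((x_e-b)_+-(x_e)_+\big)|u(t)|^2dx+2\int_0^t\int_{x_e>0}\Pi\cdot e\,dx\,d\tau .$$
This makes sense for every $f\in H^1$, and $|\Gamma(t,b)|\lesssim|b|+t$. If $f\in\Sigma_1$, then $\Gamma$ differs from $\int(x_e-b)_+|u(t)|^2dx$ by a constant.

In order to treat bounded test functions and moments at the same time, we introduce for $\Lambda\geq1$ the bounded even weights
$$\omega(r)=\omega_\Lambda(r)=\Big(\frac{1+r^2}{1+\Lambda^{-2}r^2}\Big)^{s-1}.$$
They are nondecreasing for $r\geq0$, and $|\omega^{(k)}|\lesssim_k\langle r\rangle^{-k}\omega$ uniformly in $\Lambda$. Inside integrals over $\R^d$, $\omega$ stands for $\omega(|x|/t)$. For Theorem \ref{velocity} only $\omega_1\equiv1$ is needed.

The following proposition is the key point of the paper.

\begin{prop}\label{key}
Let $a>0$. There are $\delta\in(0,1)$ and $T_*,C>0$ with the following property. Let $\varphi$ be continuous and supported in $[a,a']$, with $a'\geq1$ and $0\leq\varphi\leq\omega$. Set
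$$\Phi(t)=\int\varphi(v)\Gamma(t,vt)\,dv .$$
Then for every $T\geq T_*$ there is a convex function $\Psi_T$ on $[T,4T]$ such that $|\Phi-\Psi_T|\leq CT^{1-\delta}K_T$ on this interval, where
$$K_T=\sup_{T\leq t\leq4T}\int\omega\min\{\langle x/t\rangle,a'\}|u|^2dx+\frac1T\int_T^{4T}\!\!\int\omega|\nabla|u||^2dx\,dt .$$
The constants $\delta,T_*,C$ do not depend on $e,\Lambda,a',\varphi$.
\end{prop}

\begin{proof}
Throughout the proof $t\in[T,4T]$, $v\in[a,a']$, and $T$ is large. We set
$$R=T^{1/2},\qquad \ell=T^{1/4},\qquad \Theta(r)=\frac\ell2\log(1+e^{2r/\ell}),\qquad \Xi(r)=\min\{1,e^{r/R}\}.$$
Then $\Theta\geq r_+$ and $0\leq\Theta'\leq\min\{1,e^{2r/\ell}\}$. The function $k=\Theta''=(2\ell)^{-1}\cosh^{-2}(r/\ell)$ satisfies $|k'|\lesssim k/\ell$ and $|k''|\lesssim k/\ell^2$. Let $\Gamma_\ell$ be defined as $\Gamma$, with $\Theta(x_e-b)$ in place of $(x_e-b)_+$. Splitting the integral at $v=|x|/t$, we find
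\begin{equation}\label{xi}
\int\varphi(v)\,\Xi(x_e-vt)\,dv\lesssim\omega(|x|/t)\min\{\langle x/t\rangle,a'\}.
\end{equation}

\medskip\noindent{\bf The sup-convolution.} We define
$$G_v(t)=\max_{b\in\R}\Big(\Gamma_\ell(t,b)-\frac{(b-vt)^2}{2R}\Big).$$
The maximum is attained, since $\partial_b\Gamma_\ell=-m(t,b)$, where
$$m(t,b)=\int\Theta'(x_e-b)|u|^2dx\in[0,M].$$
Let $b=b(t,v)$ be the largest maximizer, which is a Borel function of $(t,v)$. The first and second order conditions are
\begin{equation}\label{contact}
vt=b+R\,m(t,b),\qquad \int k(x_e-b)|u|^2dx\leq\frac1R .
\end{equation}
In particular $vt-RM\leq b\leq vt$. As $\Gamma_\ell$ is nonincreasing in $b$, we get
$$\Gamma(t,vt)\leq G_v(t)\leq\Gamma_\ell(t,vt-RM).$$
Since $\Theta(r+RM)-r_+\lesssim R\,\Xi(r)$, it follows from \eqref{xi} that
\begin{equation}\label{approx}
0\leq\int\varphi(v)G_v(t)\,dv-\Phi(t)\lesssim RK_T .
\end{equation}

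Let $v<v'$. Adding the two inequalities which express the maximality of $b(t,v)$ and $b(t,v')$, we see that $b(t,v)\leq b(t,v')$. Since $m$ is nonincreasing in $b$, the first relation in \eqref{contact} then gives
$$b(t,v')-b(t,v)\geq t(v'-v).$$
Moreover $\varphi(v)\lesssim\omega(b(t,v)/t)$. Therefore, for every Borel function $Q\geq0$,
\begin{equation}\label{expand}
\int\varphi(v)\,Q(b(t,v))\,dv\lesssim\frac1t\int_\R\omega(b/t)\,Q(b)\,db .
\end{equation}

\medskip\noindent{\bf The second derivative in time.} For $c\in\R$ let $h_c(t)=\Gamma_\ell(t,vt+c)$. Then $h_c'=\mathcal I_A$ with $A=\Theta(x_e-vt-c)$, and \eqref{virial} gives
$$h_c''=\int\Big(k\,|(2i\,e\cdot\nabla+v)u|^2-k''|u|^2-2kP+2\Theta'\,e\cdot\nabla V\,|u|^2\Big)dx,$$
where $k$ and $\Theta'$ are evaluated at $x_e-vt-c$. This is continuous in $t$ and bounded uniformly in $c$. Hence $G_v=\max_c(h_c-c^2/2R)$ is semiconvex, and the singular part of the measure $G_v''$ is nonnegative. At almost every $t$ the function $G_v$ has a second order Taylor expansion, and it is touched from below by $h_c-c^2/2R$ with $c=b(t,v)-vt$. Dropping the positive term, we obtain in the sense of distributions
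\begin{equation}\label{second}
G_v''(t)\geq-C\,\mathcal R(t,v),
\end{equation}
where, with $k$ and $\Theta'$ evaluated at $x_e-b(t,v)$,
$$\mathcal R(t,v)=\int\Big(\ell^{-2}k|u|^2+\sum_{i=1,2}k|u|^{p_i+2}+\Theta'|\nabla V||u|^2\Big)dx .$$

\medskip\noindent{\bf Estimate of $\mathcal R$.} Let $p\in\{p_1,p_2\}$ and $\zeta(x)=\ell\,k(x_e-b)\leq1$. By \eqref{contact}, $\|\zeta^{1/2}u\|_{L^2}^2\leq\ell/R=T^{-1/4}$. Choose $\vartheta\in(0,1/p]$ so small that $\frac1{p+2}=\frac\vartheta2+\frac{1-\vartheta}\rho$ with $p+2<\rho<2^*$. Then
$$\|\zeta^{1/(2p)}u\|_{L^{p+2}}\leq\|\zeta^{\vartheta/2}u\|_{L^{p+2}}\leq\|\zeta^{1/2}u\|_{L^2}^\vartheta\|u\|_{L^\rho}^{1-\vartheta}\lesssim T^{-\vartheta/8}.$$
By the H\"older inequality and the Sobolev embedding applied to $\zeta^{1/4}|u|$,
$$\int\zeta|u|^{p+2}dx\leq\|\zeta^{1/(2p)}u\|_{L^{p+2}}^p\|\zeta^{1/4}u\|_{L^{p+2}}^2\lesssim T^{-p\vartheta/8}\int\zeta^{1/2}\big(|\nabla|u||^2+|u|^2\big)dx .$$
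Thus, for some $\delta\in(0,\epsilon_0/2]$, the first two terms of $\mathcal R$ are bounded by $CT^{-\delta}Q(b(t,v))$, where
$$Q(b)=\frac1\ell\int e^{-|x_e-b|/\ell}\big(|\nabla|u||^2+|u|^2\big)dx .$$

We now look at the potential. If $x_e\geq vt/4$, then $|\nabla V|\lesssim T^{-1-\epsilon_0}$. Otherwise $b-x_e\geq aT/4$, and $e^{(x_e-b)/\ell}\lesssim T^{-2}$. In both cases
$$\Theta'(x_e-b)|\nabla V|\lesssim T^{-1-\epsilon_0}\min\{1,e^{(x_e-b)/\ell}\}\lesssim T^{-1-\epsilon_0}\,\Xi(x_e-vt).$$
By \eqref{expand} and \eqref{xi}, the function $\mathcal R(t)=\int\varphi(v)\mathcal R(t,v)dv$ satisfies
$$\mathcal R(t)\lesssim T^{-1-\delta}\int\omega\big(|\nabla|u||^2+|u|^2\big)dx+T^{-1-\epsilon_0}K_T .$$
Hence $\int_T^{4T}\mathcal R(t)dt\lesssim T^{-\delta}K_T$. By \eqref{second} the function
$$\Psi_T(t)=\int\varphi(v)G_v(t)\,dv+C\int_T^t(t-\tau)\mathcal R(\tau)\,d\tau$$
is convex, and we conclude by \eqref{approx}.
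\end{proof}

\section{Proof of Theorem \ref{velocity}}

Let $\psi\in C_c^\infty(0,\infty)$ be real, with $|\psi''|\leq1$. We apply Proposition \ref{key} with $\omega\equiv1$ to the positive and negative parts of $\psi''$. By \eqref{bounded}, $K_T$ is bounded in $T$. Hence Lemma \ref{almost} shows that
$$\frac1t\int\psi''(v)\Gamma(t,vt)\,dv=\int\psi(x_e/t)|u(t,x)|^2dx$$
has a limit as $t\to\infty$. In this identity we used $\int\psi''=0$ and $\int\psi''(v)(r-v)_+dv=\psi(r)$.

Since $(\mu_t)$ is tight, it is enough to show that two weak limit points $\mu,\mu'$ coincide. By the above, applied to $e$ and $-e$, their images under $v\mapsto v\cdot e$ agree on $\R\setminus\{0\}$. Both images have mass $M$, so they agree on $\R$. As $e$ is arbitrary, $\mu$ and $\mu'$ have the same Fourier transform. \qed

\section{Proof of Theorem \ref{moments}}

If $\int|v|^{2s}d\mu=\infty$, then \eqref{momlim} follows by lower semicontinuity. So we assume that this integral is finite, and we prove that $|v|^{2s}$ is uniformly integrable with respect to $\mu_t$ as $t\to\infty$. We fix $T_0\geq\max\{T_*,2\}$, where $T_*$ corresponds to $a=1$, and we set
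$$\mathcal M_\Lambda=\sup_{t\geq T_0/2}\int\omega_\Lambda(|v|)\langle v\rangle^2d\mu_t .$$
This is finite, because $\omega_\Lambda$ is bounded and $\|xu(t)\|_{L^2}=O(t)$. Below, the constants do not depend on $\Lambda$ and $T_0$, unless indicated.

\medskip\noindent{\bf First we show that $K_T\lesssim\mathcal M_\Lambda$ for $T\geq T_0$.}
Only the gradient term requires a proof. Let $g(y)=\int_0^{|y|}r\omega(r)dr$. Then
$$\nabla^2g\geq\omega\,\mathrm{Id},\qquad|\nabla^2g|+|\Delta^2g|\lesssim\omega,\qquad|\nabla g|=\omega|y|,\qquad0\leq g\leq\omega|y|^2 .$$
In particular $|\nabla g(x/t)||\nabla V|\lesssim\omega/t$. By the Gagliardo--Nirenberg inequality, for every $\epsilon>0$,
$$\int\omega|u|^{p_i+2}dx\lesssim\|\omega^{1/2}u\|_{L^{p_i+2}}^2\leq\epsilon\int\omega|\nabla|u||^2dx+C_\epsilon\int\omega|u|^2dx .$$
Hence, by \eqref{conic}, the function $Y(t)=t\int g\,d\mu_t$ satisfies
$$Y''(t)\geq\frac1t\int\omega|\nabla|u||^2dx-\frac Ct\mathcal M_\Lambda,\qquad0\leq Y(t)\leq t\mathcal M_\Lambda .$$
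We multiply by $\zeta(t/T)$, where $0\leq\zeta\in C_c^\infty(1/2,8)$ equals $1$ on $[1,4]$. Two integrations by parts give the claim.

\medskip\noindent{\bf Next we compare $\mu_t$ with $\mu$.}
Let $\varphi$ be as in Proposition \ref{key} with $a=1$, and let $\gamma(r)=\int\varphi(v)(r-v)_+dv$. Up to an additive constant, $\Phi(t)=t\int\gamma(v\cdot e)d\mu_t$. Since $\gamma$ grows linearly and the second moments of $\mu_t$ are bounded, $\Phi(t)/t\to\int\gamma(v\cdot e)d\mu$. So \eqref{almostbound} gives, for $t\geq T_0$,
\begin{equation}\label{compare}
\int\gamma(v\cdot e)\,d\mu_t\leq\int\gamma(v\cdot e)\,d\mu+\frac{T_0}t\int\gamma(v\cdot e)\,d\mu_{T_0}+CT_0^{-\delta}\mathcal M_\Lambda .
\end{equation}
By monotone convergence, \eqref{compare} also holds for
$$\gamma_\Lambda(r)=\int_1^\infty\omega_\Lambda(v)(r-v)_+dv .$$
If $e$ runs over the $2d$ signed coordinate vectors, then
\begin{equation}\label{equiv}
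\omega_\Lambda(|v|)\langle v\rangle^2\lesssim1+\sum_e\gamma_\Lambda(v\cdot e)\lesssim\langle v\rangle^{2s}.
\end{equation}
We sum \eqref{compare} over $e$, and we use the hypothesis of the theorem on $[T_0/2,T_0]$. This yields
$$\mathcal M_\Lambda\leq C(T_0,u)+CT_0^{-\delta}\mathcal M_\Lambda .$$
For $T_0$ large we absorb the last term and get $\sup_\Lambda\mathcal M_\Lambda<\infty$. This supremum can only decrease when $T_0$ increases.

Now we let $\Lambda\to\infty$ in \eqref{compare}, then $t\to\infty$, and finally $T_0\to\infty$. With $\gamma_\infty=\sup_\Lambda\gamma_\Lambda$ we obtain
$$\limsup_{t\to\infty}\int\gamma_\infty(v\cdot e)\,d\mu_t\leq\int\gamma_\infty(v\cdot e)\,d\mu<\infty .$$
Together with the weak convergence of $\mu_t$, this shows that the nonnegative continuous function $\gamma_\infty(v\cdot e)$ is uniformly integrable as $t\to\infty$. By \eqref{equiv} with $\Lambda\to\infty$, so is $|v|^{2s}$. \qed

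\section{Proof of Theorem \ref{resolution}}

We fix an admissible pair, $\frac2q+\frac dr=\frac d2$, and we set
$$r_i=\frac{p_i+2-q}{1+\frac2d-\frac q2},\qquad i=1,2 .$$
We take $q=5$ if $d=1$, $q=3$ if $d=2$, and $q>2$ close to $2$ if $d\geq3$. By \eqref{hypF} and \eqref{short} we then have $2<q<2+4/d$ and $r,r_1,r_2\in(2,2^*)$.

For a time interval $I$ let $S(I)=L^q(I;L^r)$ and $S'(I)=L^{q'}(I;L^{r'})$. For $\theta\in(0,1)$ let $X_{i,\theta}(I)=L^{q/\theta}(I;L^\rho)$, where $\frac1\rho=\frac\theta r+\frac{1-\theta}{r_i}$. The H\"older inequality gives
\begin{equation}\label{interp}
\|U\|_{X_{i,\theta}}\leq\|U\|_S^\theta\|U\|_{L^\infty L^{r_i}}^{1-\theta}
\end{equation}
and, with $\theta_i=(q-2)/p_i$ and $\theta_i'=(q-1)/(p_i+1)$,
\begin{equation}\label{holder}
\big\||U|^{p_i}z\big\|_{S'}\leq\|U\|_{X_{i,\theta_i}}^{p_i}\|z\|_S,\qquad\big\||U|^{p_i+1}\big\|_{S'}=\|U\|_{X_{i,\theta_i'}}^{p_i+1}.
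\end{equation}
We shall use freely the Strichartz estimates for $e^{it\Delta}$, from $L^1L^2+S'$ to $L^\infty L^2\cap S$ (see \cite{Ca}).

Let $\epsilon_*\in(0,1)$, to be chosen in the next proof. We consider the finite set
$$\mathcal V=\{0\}\cup\{v:\mu(\{v\})\geq\epsilon_*\}=\{v_0,\dots,v_J\},$$
and we write
$$\mathcal O=\R^d\setminus\mathcal V,\qquad\mathcal K_\eta(t)=\{x:\dist(x/t,\mathcal V)\geq\eta\},\qquad I_n=[2^n,2^{n+1}].$$

\begin{prop}\label{block}
If $\epsilon_*$ is small, depending only on $d,F,E$, then for every $\eta\in(0,1)$
$$\sup_{n\geq0}\|\mathbf 1_{\mathcal K_\eta}u\|_{S(I_n)}<\infty .$$
\end{prop}

\begin{proof}
For $t$ large, every unit cube $Q$ meeting $\mathcal K_{\eta/4}(t)$ satisfies $\|u(t)\|_{L^2(Q)}^2\leq\epsilon_*$. Indeed, otherwise tightness and Theorem \ref{velocity} would produce an atom of $\mu$ in $\mathcal O$ of mass at least $\epsilon_*$. On such a cube, the Gagliardo--Nirenberg inequality gives
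$$\|u\|_{L^{r_i}(Q)}^{r_i}\lesssim\epsilon_*^{c}\,\|u\|_{H^1(Q)}^2$$
for some $c>0$. Summing over $Q$ and decreasing $c$, we get for large $t$
\begin{equation}\label{small}
\|u(t)\|_{L^{r_i}(\mathcal K_{\eta/4}(t))}\leq C\epsilon_*^c,
\end{equation}
where $C,c>0$ depend only on $d,F,E$.

Let $t_0$ be large. We set $L=\eta t_0/(10+10\max_j|v_j|)$, $I=[t_0,t_0+L]$, and
$$\Omega_\tau=\Big\{x:\min_j|x-t_0v_j|\geq\frac{\eta t_0}2+\tau\Big\},\qquad1\leq\tau\leq L .$$
For $t\in I$ we have $\mathcal K_\eta(t)\subset\Omega_L\subset\Omega_1\subset\mathcal K_{\eta/4}(t)$. Also $L|V|\leq1$ on $\Omega_1$, by \eqref{short}. We define
$$\sigma(\tau)=\sup\big\{\|\mathbf 1_{\Omega_\tau}u\|_{S(I')}:\ I'\subset I\text{ an interval},\ |I'|\leq\tau\big\}.$$

By the Sobolev embedding, $\sigma(\tau)\leq C_1$ for $\tau\leq2$. If $2\tau\leq L$, we choose a cut-off $0\leq\zeta\leq1$, equal to $1$ on $\Omega_{2\tau}$ and supported in $\Omega_\tau$, with $|\nabla\zeta|+|\Delta\zeta|\leq C_d/\tau$. We apply the Strichartz estimates to $\zeta u$ on an interval of length at most $2\tau$. The commutator $[\Delta,\zeta]u$ and the term $\zeta Vu$ are bounded in $L^1L^2$ by a constant depending only on $d$ and $E$. For the nonlinear term we cut the interval into two halves and use \eqref{holder}, \eqref{interp} and \eqref{small}. We obtain
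$$\sigma(2\tau)\leq C_1+C_1\epsilon_*^{c'}\sigma(\tau)^{q-1},$$
with $C_1,c'>0$ depending only on $d,F,E$.

If $\epsilon_*^{c'}(2C_1)^{q-1}\leq1$, an induction on $\tau=2^{-m}L$ gives $\sigma(L)\leq2C_1$. The interval $I_n$ is covered by a bounded number of such intervals $I$, and the proof is complete.
\end{proof}

The next statement is an analogue of the propagation estimate of \cite{G}.

\begin{prop}\label{propag}
For every $\chi\in C_c^\infty(\mathcal O)$,
$$\int_1^\infty\|\chi(x/t)Du(t)\|_{L^2}^2\frac{dt}t<\infty .$$
\end{prop}

\begin{proof}
Let $\lambda_j$ be the affine function tangent to $\langle y\rangle$ at $v_j$. Let $g$ be a mollification of
$$\max\{\langle y\rangle,\lambda_0+\epsilon,\dots,\lambda_J+\epsilon\}.$$
If $\epsilon$ and the mollification radius are small, then $g$ is convex, it is affine near every $v_j$ and constant near $0$, and $\nabla^2g\geq c\,\mathrm{Id}$ on $\supp\chi$ for some $c>0$. The derivatives of $g$ and the function $g-y\cdot\nabla g$ are bounded. So $\mathcal I_A$ is bounded for $A=tg(x/t)$.

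We integrate \eqref{conic} in time. The terms with $\Delta^2g$ and $\nabla V$ are $O(t^{-1-\epsilon_0})$. The nonlinear term is supported in some $\mathcal K_\eta(t)$. By Proposition \ref{block}, \eqref{interp} and \eqref{holder}, its integral over $I_n$ is at most
$$C2^{-n}\sum_{i=1,2}\int_{I_n}\int_{\mathcal K_\eta(t)}|u|^{p_i+2}dx\,dt\leq C_\eta2^{-n}.$$
This is summable, and the conclusion follows.
\end{proof}

For $\chi\in C_c^\infty(\mathcal O)$, the function $w=\chi(x/t)u$ solves
\begin{equation}\label{weq}
(i\partial_t+\Delta)w=-\chi F(u)+h,\qquad h=-\frac it\nabla\chi\cdot Du+\frac1{t^2}\Delta\chi\,u-\chi Vu .
\end{equation}
By Proposition \ref{propag}, the sequence
\begin{equation}\label{alpha}
\alpha_n=2^{-n}+\|h\|_{L^1(I_n;L^2)}+\inf_{t\in I_n}\|Dw(t)\|_{L^2}
\end{equation}
belongs to $\ell^2$. We use this to make the bounds of Proposition \ref{block} summable.

\begin{prop}\label{global}
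For every $\chi\in C_c^\infty(\mathcal O)$ we have $\chi(x/t)F(u)\in S'([1,\infty))$.
\end{prop}

\begin{proof}
By \eqref{holder} it is enough to prove that $w\in X_{i,\theta}([1,\infty))$ for all $\chi$, $i$ and $\theta$. The idea is to compare $w$ with its Galilean boosts. Constants may now depend on $\chi$ and $u$.

Take $\tilde\chi\in C_c^\infty(\mathcal O)$ equal to $1$ near $\supp\chi$, and set
$$U=\tilde\chi(x/t)u,\qquad\kappa_n=\sum_{i=1,2}\|U\|_{X_{i,\theta_i}(I_n)}^{p_i}.$$
The sequence $\kappa_n$ is bounded, by Proposition \ref{block} and \eqref{interp}. For $\xi\in\R^d$ we write
$$w^\xi(t,x)=e^{i\xi\cdot x-i|\xi|^2t}w(t,x-2t\xi)=\big(e^{it\xi\cdot D}w(t)\big)(x),\qquad z_\xi=w^\xi-w .$$
The boost commutes with $i\partial_t+\Delta$ and with $F$, and it preserves all our norms. Moreover
\begin{equation}\label{start}
\|z_\xi(t)\|_{L^2}\leq t|\xi|\,\|Dw(t)\|_{L^2}.
\end{equation}

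Let $|\xi|\leq2^{-n_0}$, where $n_0$ is so large that $\tilde\chi=1$ within distance $2^{1-n_0}$ of $\supp\chi$. Since $|\chi(y-2\xi)-\chi(y)|\lesssim|\xi|$, we get from \eqref{hypF}
$$\big|(\chi F(u))^\xi-\chi F(u)\big|\lesssim\sum_{i=1,2}\big(|U|^{p_i}+|U^\xi|^{p_i}\big)\big(|z_\xi|+|\xi||U^\xi|\big).$$
By \eqref{holder}, the $S'(I_n)$ norm of the left hand side is at most $C\kappa_n\|z_\xi\|_{S(I_n)}+C|\xi|$. We subdivide $I_n$ into a bounded number of intervals on which $U$ is small in the spaces $X_{i,\theta_i}$. The Strichartz estimates and \eqref{weq} then give
$$\|z_\xi\|_{S(I_n)}+\|z_\xi\|_{L^\infty(I_n;L^2)}\lesssim\inf_{t\in I_n}\|z_\xi(t)\|_{L^2}+\alpha_n+|\xi| .$$
Inserting this in the Duhamel formula, we obtain
$$\|z_\xi(2^{n+1})\|_{L^2}\leq(1+C\kappa_n)\|z_\xi(2^n)\|_{L^2}+C(\alpha_n+|\xi|).$$
If $|\xi|\leq2^{-m}$ with $m\geq n_0$, then $|\xi|\leq\alpha_m$, and $\inf_{I_m}\|z_\xi\|_{L^2}\leq2\alpha_m$ by \eqref{start}. By iteration, for $n\geq m$,
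\begin{equation}\label{B}
\|z_\xi\|_{S(I_n)}\lesssim B_{m,n}:=(n-m+1)\prod_{l=m}^{n-1}(1+C\kappa_l)\,\sum_{l=m}^n\alpha_l .
\end{equation}

Let $W=|w|$, and let $A_mW(t,x)$ be the average of $W(t,x-2t\xi)$ over $|\xi|\leq2^{-m}$. Then $|W-A_mW|$ is bounded by the average of $|z_\xi|$. On $I_n$, for $n\geq n_0$, we write
$$W=A_{n_0}W+\sum_{m=n_0}^nW_m,$$
where $W_m=A_{m+1}W-A_mW$ for $m<n$, and $W_n=W-A_nW$. By \eqref{B} and Proposition \ref{block},
$$\|W_m\|_{S(I_n)}\lesssim\min\{1,B_{m,n}\},\qquad\|A_{n_0}W\|_{S(I_n)}\lesssim1 .$$
Let $c=d(\frac12-\frac1{r_i})>0$. By the Young inequality, and by the Sobolev embedding for $m=n$,
$$\|W_m\|_{L^\infty(I_n;L^{r_i})}\lesssim2^{-c(n-m)},\qquad\|A_{n_0}W\|_{L^\infty(I_n;L^{r_i})}\lesssim2^{-cn}.$$
Therefore \eqref{interp} gives, with $c'=c(1-\theta)$,
\begin{equation}\label{sum}
\|w\|_{X_{i,\theta}(I_n)}\lesssim2^{-c'n}+\sum_{k=0}^{n-n_0}2^{-c'k}\min\{1,B_{n-k,n}\}^\theta .
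\end{equation}

We use \eqref{sum} twice. For fixed $k$ we have $B_{n-k,n}\to0$ as $n\to\infty$. So the left hand side of \eqref{sum} tends to zero, by dominated convergence. This holds for every cut-off, in particular for $\tilde\chi$, and hence $\kappa_n\to0$.

It follows that, for every $\epsilon>0$, the product in \eqref{B} is at most $C_\epsilon2^{\epsilon(n-m)}$. Since $(\alpha_n)\in\ell^2\subset\ell^q$, we get
$$\Big(\sum_{n\geq n_0+k}B_{n-k,n}^q\Big)^{1/q}\lesssim_\epsilon(k+1)^22^{\epsilon k}.$$
Choosing $\epsilon<c'$, we see that the right hand side of \eqref{sum} belongs to $\ell^{q/\theta}$, as desired.
\end{proof}

\noindent{\em End of the proof of Theorem \ref{resolution}.}
We first record an elliptic estimate. Let $a,\tilde a\in C_c^\infty(\R^d)$ with $\tilde a=1$ on $\supp a$. Let $\beta$ be smooth and constant outside a compact set, with $\supp\beta\cap\supp a=\emptyset$. Then, for $t\geq1$ and $z\in H^1$,
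\begin{equation}\label{elliptic}
\|a(x/t)\beta(\vv)z\|_{L^2}\lesssim\|\tilde a(x/t)Dz\|_{L^2}+t^{-1}\|z\|_{L^2}.
\end{equation}
Indeed, we have
$$a(y)\beta(v)=\sum_{k=1}^dc_k(y,v)\,\tilde a(y)(y_k-v_k),\qquad c_k=a(y)\beta(v)\frac{y_k-v_k}{|y-v|^2},$$
and all derivatives of $c_k$ are $O(\langle v\rangle^{-1})$. So \eqref{elliptic} follows from the composition and $L^2$ boundedness theorems of the semiclassical calculus in $y=x/t$, with parameter $1/t$ (see \cite[Chapter 4]{Z}).

\medskip\noindent{\bf Construction of $f_+$.}
Let $b,\chi\in C_c^\infty(\mathcal O)$ be real, with $\chi=1$ near $\supp b$. We claim that
\begin{equation}\label{cauchy}
b(\vv)e^{-it\Delta}w(t)\quad\text{converges in }L^2\text{ as }t\to\infty .
\end{equation}
Let $\|\phi\|_{L^2}=1$ and $z=e^{it\Delta}b(\vv)\phi$, so that $\|z\|_{H^1}\lesssim1$. We apply \eqref{conic} to the free wave $z$, with $g=\langle y\rangle$. For every $\tilde a\in C_c^\infty$ this gives
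$$\int_1^\infty\|\tilde a(x/t)Dz\|_{L^2}^2\frac{dt}t\lesssim1 .$$
Choose $a_1\in C_c^\infty$ equal to $1$ on $\supp\nabla\chi$ and vanishing near $\supp b$. Choose $\beta\in C_c^\infty$ equal to $1$ on $\supp b$ and vanishing near $\supp a_1$. Since $z=\beta(\vv)z$, \eqref{elliptic} gives
$$\int_1^\infty\|a_1(x/t)z\|_{L^2}^2\frac{dt}t\lesssim1 .$$
By \eqref{weq}, \eqref{short} and the Strichartz and Cauchy--Schwarz inequalities, for $t_2>t_1\geq1$,
\begin{multline*}
\big|\langle w(t_2),z(t_2)\rangle-\langle w(t_1),z(t_1)\rangle\big|\\
\lesssim\|\chi F(u)\|_{S'([t_1,\infty))}+t_1^{-\epsilon_0}+\Big(\int_{t_1}^\infty\|\nabla\chi\cdot Du\|_{L^2}^2\frac{dt}t\Big)^{1/2}.
\end{multline*}
The right hand side does not depend on $\phi$, and it tends to zero by Propositions \ref{propag} and \ref{global}. This proves \eqref{cauchy}.

By \eqref{dollard}, $\langle u(t)-w(t),z(t)\rangle\to0$. The functions $b(\vv)\phi$, as $b$ and $\phi$ vary, are dense in $L^2$. Hence $e^{-it\Delta}u(t)$ has a weak limit $f_+$, which lies in $H^1$ by \eqref{bounded}. The limit in \eqref{cauchy} is $b(\vv)f_+$.

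\medskip\noindent{\bf The remainder lives on $\mathcal V$.}
Let $Z(t)=u(t)-e^{it\Delta}f_+$, and let $\mu_+=2^{-d}|\hat f_+(v/2)|^2dv$. We expand the square and use Theorem \ref{velocity}, \eqref{dollard} and the weak convergence. For every bounded continuous $\psi$ we get
\begin{equation}\label{defect}
\lim_{t\to\infty}\int\psi(x/t)|Z(t)|^2dx=\int\psi\,d(\mu-\mu_+).
\end{equation}
Given a real $a\in C_c^\infty(\mathcal O)$, we choose $b$ and $\chi$ as above with $b=1$ near $\supp a$. Then
$$a(x/t)u=a(x/t)b(\vv)w+a(x/t)(1-b(\vv))w .$$
By \eqref{cauchy} and \eqref{dollard}, the first term is $a(x/t)e^{it\Delta}f_++o(1)$ in $L^2$. By \eqref{elliptic} and \eqref{alpha}, the second term tends to zero along a sequence $t_n\in I_n$. So the limit in \eqref{defect} vanishes for $\psi=a^2$. Thus $\mu-\mu_+$ is supported in $\mathcal V$, which is \eqref{mu} with $m_j=\mu(\{v_j\})$.

By \eqref{defect} and a diagonal argument, there is a function $\eta(t)\to0$, with $t\eta(t)\geq1$, such that the $L^2$ norm of $Z(t)$ on $\mathcal K_{\eta(t)}(t)$ tends to zero. Let $0\leq\zeta\leq1$ be a smooth cut-off, equal to $1$ on the unit ball and supported in the ball of radius $2$. We set
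$$u_j(t,x)=\zeta\Big(\frac{x-v_jt}{t\eta(t)}\Big)Z(t,x).$$
These functions are bounded in $H^1$ and have the required supports. By \eqref{defect}, $\|u_j(t)\|_{L^2}^2\to m_j$. Moreover $Z-\sum_ju_j$ tends to zero in $L^2$ and is bounded in $H^1$, so \eqref{decomp} follows by interpolation. Finally, \eqref{final} is a consequence of \eqref{mu} and Theorem \ref{moments}. \qed

\end{document}
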